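\documentclass[11pt, a4paper]{article}
\usepackage{hyperref}
\usepackage{amsfonts, amsmath, amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}
\title{Edge-colourings and Schreier decorations of trees as factors of iid}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
\begin{minipage}{125mm}
{\bf Abstract.} A random decoration of the $d$-regular tree $T_d$ is a \emph{factor of iid} if it is obtained from independent vertex labels by a measurable rule that commutes with all automorphisms. In 2011 Lyons and Nazarov constructed a perfect matching of $T_d$ in this way, and $d+1$ colours are known to suffice for a proper edge-colouring. Here we show that $d$ colours suffice for every $d\ge3$. We also show that for every $k\ge2$ the Cayley diagram of the free group of rank $k$ is a factor of iid on $T_{2k}$. Both results are special cases of a measurable version of K\H{o}nig's line colouring theorem, and of its oriented analogue, which we prove for all acyclic graphings with a spectral gap.
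\end{minipage}
\end{center}

\section{Introduction}

An edge-colouring is \emph{proper} if adjacent edges have different colours. A \emph{Schreier decoration} with $k$ colours is an orientation and a $k$-colouring of the edges such that every vertex has at most one incoming and at most one outgoing edge of each colour. A proper $d$-edge-colouring of the $d$-regular tree $T_d$ identifies it with the Cayley graph of the free product $\Z_2^{*d}$. A Schreier decoration of $T_{2k}$ with $k$ colours identifies it with the Cayley graph of the free group $F_k$. Both are easy to construct starting from a root, and the problem is to construct them without one.

\begin{definition}
Give the vertices of $T_d$ independent uniform labels from $[0,1]$. A random decoration of $T_d$ is a \emph{factor of iid} if it is a measurable $\Aut(T_d)$-equivariant function of these labels.
\end{definition}

Lyons and Nazarov~\cite{LN11} proved that for $d\ge3$ the tree $T_d$ has a perfect matching which is a factor of iid. Perfect matchings can be removed one at a time until the degree is $2$. What remains are two-way infinite paths, and these cannot be properly $2$-edge-coloured from fresh labels. This gives a colouring with $d+1$ colours. For Schreier decorations, Bencs, Hru\v{s}kov\'a and T\'oth~\cite{BHT24} obtained the underlying balanced orientation as a factor of iid.

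It is a well-known question whether $d$ colours suffice, and another whether $T_{2k}$ has a Schreier decoration which is a factor of iid; see~\cite{BHT24,Ly17}. To our knowledge, neither has been answered for any degree. We answer both.

\begin{theorem}\label{thm:fiid}
For every $d\ge3$, the tree $T_d$ has a proper $d$-edge-colouring which is a factor of iid. For every $k\ge2$, the tree $T_{2k}$ has a Schreier decoration with $k$ colours which is a factor of iid.
\end{theorem}

The natural setting for such questions is that of graphings, which are defined in Section~\ref{sec:prelim}. Cs\'oka, Lippner and Pikhurko~\cite{CLP16} showed that a graphing of maximum degree $d$ without odd circuits has a measurable proper $(d+1)$-edge-colouring. Greb\'ik and Pikhurko~\cite{GP20} extended this to all graphings. With $d$ colours one can colour all but an arbitrarily small proportion of the edges of a graphing without odd circuits, and approximate Schreier decorations exist as well~\cite{Gr22,To21}. Exact solutions need not exist: Kun~\cite{Ku21} constructed acyclic $d$-regular graphings with no measurable perfect matching for every $d\ge3$. We show that a spectral gap rules out such examples.

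\begin{theorem}\label{thm:graphing}
Let $G$ be an acyclic graphing with a spectral gap and maximum degree at most $d$. Then $G$ has a measurable proper $d$-edge-colouring. If $d$ is even, then $G$ also has a measurable Schreier decoration with $d/2$ colours.
\end{theorem}

Theorem~\ref{thm:fiid} has the following consequence for arbitrary processes on trees. The use of Cayley diagrams for this purpose is due to Thornton~\cite{Th20}.

\begin{corollary}\label{cor:group}
Let $d\ge3$, and let $\Gamma$ be $\Z_2^{*d}$ or, for even $d$, the free group $F_{d/2}$. If a process on the vertices of $T_d$ has an $\Aut(T_d)$-invariant law and is a $\Gamma$-equivariant function of iid labels, then its law is that of a factor of iid.
\end{corollary}

For cubic graphs a proper $3$-edge-colouring is a nowhere-zero $(\Z_2\times\Z_2)$-flow. Our method has a parallel in the treatment of these flows by Goedgebeur, M\'a\v{c}ajov\'a and Renders~\cite{GMR23}. They write a $4$-flow as a combination of two $2$-flows, so that every circuit in either of the two families carries a free binary choice. When a cubic graph is only almost colourable, they spend these choices on making the two families fit together where the colouring fails.

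In a forest the circuits become infinite lines. A binary choice for a whole line is not available measurably, but a choice for a very long segment creates almost no new errors. We make such choices at random, on a small proportion of the segments in one family. This turns the lines of the other family into random walks. By the spectral gap, a walk that starts at one error often reaches another error soon, and the first error can then be repaired cheaply.

The repair is K\H{o}nig's classical exchange along an alternating path. The scheme of making summable corrections and passing to the limit is that of Elek and Lippner~\cite{EL10} and of~\cite{LN11}. The new ingredient is the random steering of the paths. It needs acyclicity, and we do not know whether Theorem~\ref{thm:graphing} holds for all graphings with a spectral gap and no odd circuits.

The remainder of the paper has two sections. In Section~\ref{sec:theory} we prove the repair lemma and three further tools. In Section~\ref{sec:algorithm} we describe and analyse one round of the algorithm, and then deduce the results above.

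\subsection{Preliminaries}\label{sec:prelim}

A \emph{graphing} is a Borel graph $G$ of bounded degree on a standard probability space $(X,\mu)$ which satisfies the \emph{mass transport principle}:
\[
\int\sum_y F(x,y)\,d\mu(x)=\int\sum_y F(y,x)\,d\mu(x)
\]
for every Borel function $F\ge0$ supported on pairs of vertices in the same component. Null sets are ignored throughout. Put
\[
\cE(f)=\int\sum_{y\sim x}(f(x)-f(y))^2\,d\mu(x).
\]
We say that $G$ has a \emph{spectral gap} if there is $\lambda>0$ with $\cE(f)\ge\lambda\Var(f)$ for all $f\in L^2(X)$. All functions are real. From now on $G$ is as in Theorem~\ref{thm:graphing}, we assume $d\ge2$, and constants depend only on $G$ and $d$.

An edge consists of two \emph{half-edges}, one at each end, and $h'$ denotes the half-edge opposite to $h$. We add \emph{dummy} half-edges, which lie on no edge, so that every vertex has exactly $d$ half-edges. For a measurable set $A$ of half-edges, $|A|$ is the integral over $x$ of the number of members of $A$ at $x$. For a set $B$ of edges, $|B|$ is the measure of its set of half-edges.

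Let $S$ be a set of $d$ labels with an involution $s\mapsto\bar s$. In the \emph{colouring case} this involution is the identity, and in the \emph{Schreier case} it has no fixed point. A \emph{frame} $\sigma$ is a measurable labelling of the half-edges which uses every label exactly once at every vertex. Frames exist, since $X$ has a Borel linear order. An edge is \emph{good} if its two labels are $s$ and $\bar s$ for some $s$, and \emph{bad} otherwise. We write $b(\sigma)$ for the measure of the set of bad edges, and $\dist(\sigma,\tau)$ for the measure of the set of half-edges on which two frames differ. In both cases, Theorem~\ref{thm:graphing} asks for a frame with $b(\sigma)=0$.

A \emph{switch} is an involution $\pi\neq\mathrm{id}$ of $S$ which commutes with $s\mapsto\bar s$. Let $\sigma$ be a frame and let $B$ be a set of edges containing all bad edges. A \emph{$\pi$-pair} consists of two half-edges at the same vertex whose labels are exchanged by $\pi$. Two $\pi$-pairs are adjacent if they contain the two halves of an edge outside $B$. Since $G$ is acyclic, the components of this adjacency are finite or infinite paths. We call them the \emph{$\pi$-lines} of $(\sigma,B)$.

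To \emph{flip} a line is to exchange the two labels in each of its pairs. If $\pi$ moves one label of an edge outside $B$, then it moves both, and the two halves lie on the same line. Hence the edges outside $B$ remain good when any set of $\pi$-lines is flipped. In the colouring case with $S=(\Z_2\times\Z_2)\setminus\{0\}$, a flip adds a non-zero group element along the line.

For random constructions every vertex receives an independent uniform seed. From the seeds we read off as many independent random variables on edges and half-edges as we need. A random decision about a finite line uses a fresh variable on its first half-edge in a fixed Borel order, so decisions about different lines are independent. A \emph{random frame} is a frame computed measurably from the seeds in each component. Expectation over the seeds is denoted by $\E$.

\section{Theoretical results}\label{sec:theory}

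For labels $s,u$ with $u\neq\bar s$, let $\rho_{s,u}$ be the switch which exchanges $s$ with $\bar u$ and $\bar s$ with $u$, and fixes all other labels. These two exchanges coincide in the colouring case and when $u=s$. Otherwise they are disjoint.

\begin{lemma}\label{lem:repair}
Let $\sigma$ be a frame, let $B$ contain its bad edges, and let $\rho=\rho_{s,u}$. Let $A$ be a set of half-edges $h$ such that $\sigma(h)=s$, $\sigma(h')=u$ and the $\rho$-line through $h$ is finite. Obtain $\tilde\sigma$ by flipping every $\rho$-line which meets $A$ independently with probability $1/2$. Then
\[
\E\, b(\tilde\sigma)\le |B|-|A|/4.
\]
If each of these lines has at most $\ell$ pairs, then $\E\dist(\sigma,\tilde\sigma)\le2\ell|A|$. The same bounds hold, with expectations on the right, if $\sigma$, $B$ and $A$ are random.
\end{lemma}
\begin{proof}
Only edges of $B$ can be bad in $\tilde\sigma$. Let $h\in A$. Its edge is bad, so it lies in $B$. The lines through $h$ and $h'$ are different, since otherwise $G$ would contain a circuit. With probability at least $1/4$ the first line is flipped and the second is not. The edge then has labels $\bar u$ and $u$, so it is good. This proves the first bound.

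For the second bound, let every half-edge of a flipped line send unit mass to a member of $A$ on that line. Each member receives at most $2\ell$. Both arguments remain valid after conditioning on the random choices that produced $\sigma$, $B$ and $A$.
\end{proof}

\subsection{Removing the randomness}

The following approximation argument is standard.

\begin{lemma}\label{lem:derandom}
Let $\sigma$ be a frame, let $\tilde\sigma$ be a random frame, and let $w\ge0$ and $\eta>0$. Then there is a frame $\tau$ with
\[
b(\tau)+w\dist(\sigma,\tau)\le\E\big[b(\tilde\sigma)+w\dist(\sigma,\tilde\sigma)\big]+\eta.
\]
\end{lemma}
\begin{proof}
At each vertex $x$, replace the labelling given by $\tilde\sigma$ by its most likely value given the seeds within distance $R$ of $x$. By martingale convergence, the expected distance between this random frame and $\tilde\sigma$ tends to $0$ as $R\to\infty$. So for large $R$ the expectation in the statement changes by less than $\eta$.

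A Borel graph of bounded degree has a Borel proper vertex-colouring with finitely many colours~\cite{KST99}. Hence we can colour $X$ with finitely many colours so that distinct vertices at distance at most $2R+2$ have different colours. Now choose one independent seed for each colour and give it to all vertices of that colour. The joint law of the seeds in any ball of radius $R+1$ is unchanged, and therefore so is the expectation. Some outcome is at most the expectation.
\end{proof}

We obtain a short proof that approximate solutions exist, which is a special case of the results in~\cite{Gr22,To21}.

\begin{corollary}\label{cor:approx}
There are frames $\sigma$ with $b(\sigma)$ arbitrarily small.
\end{corollary}
\begin{proof}
Let $b(\sigma)=\eps>0$ and let $B$ be the set of bad edges. For some $s,u$ with $u\ne\bar s$, the set $A$ of half-edges $h$ with $\sigma(h)=s$ and $\sigma(h')=u$ has $|A|\ge\eps/d^2$. The $\rho_{s,u}$-line through $h\in A$ ends at $h$. Almost every such line is finite, as we see by letting each pair of a one-way infinite line send unit mass to its end. Lemmas~\ref{lem:repair} and~\ref{lem:derandom} give a frame $\tau$ with $b(\tau)\le(1-1/(5d^2))\eps$, and we repeat.
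\end{proof}

These frames need not converge, because the flipped lines may be long.

\subsection{Reduction to the double cover}

The \emph{double cover} of $G$ is the graphing on $X\times\{1,2\}$, with the product probability measure, in which $(x,j)\sim(y,3-j)$ whenever $x\sim y$.

\begin{lemma}\label{lem:cover}
Either the double cover has a spectral gap, or it is the disjoint union of two copies of $G$, each of which contains exactly one of $(x,1)$ and $(x,2)$ for almost every $x$.
\end{lemma}
\begin{proof}
Put $\mathcal F(g)=\int\sum_{y\sim x}(g(x)+g(y))^2d\mu(x)$. A function on the double cover can be written as $f(x)+(-1)^jg(x)$. Its energy is $\cE(f)+\mathcal F(g)$ and its variance is $\Var(f)+\|g\|^2$. So if the double cover has no spectral gap, there are functions $g_n$ with $\|g_n\|=1$ and $\mathcal F(g_n)\to0$.

Since $\cE(|g_n|)\le\mathcal F(g_n)$, the spectral gap of $G$ gives $|g_n|\to1$ in $L^2$. Let $t_n\in\{1,-1\}$ be the sign of $g_n$. Then $\|t_n-g_n\|\to0$, so $\mathcal F(t_n)\to0$. Moreover,
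\[
\cE(t_nt_m)\le2\mathcal F(t_n)+2\mathcal F(t_m),
\]
and hence $|\int t_nt_m|\to1$ as $n,m\to\infty$. After changing signs, a subsequence of $(t_n)$ converges in $L^2$ to a function $t\colon X\to\{1,-1\}$ with $\mathcal F(t)=0$. The set $\{(x,j):t(x)=(-1)^j\}$ and its complement are the required copies.
\end{proof}

\subsection{Sufficient conditions for a walk to end early}

Consider a Markov chain on a probability space $Y$ which may be killed at each step. Let $K$ be its transition operator on $L^2(Y)$, so that $K1\le1$, and assume that also $K^*1\le1$. Put
\[
\kappa=1-K1\qquad\text{and}\qquad\iota=1-K^*1.
\]
Thus $\kappa$ is the probability of being killed in one step, and $\iota$ is the same quantity for the reversed chain.

\begin{lemma}\label{lem:hit}
For every $\beta\in(0,1]$ the following holds for all sufficiently small $\eps>0$. Put $\gamma=\eps^{0.3}$ and $N=\lceil\eps^{-0.9}\rceil$, and let $\nu$ be the indicator function of a set of measure at least $\beta\eps$. Suppose that one of the following conditions is satisfied.
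\begin{enumerate}
\item[(a)] $\langle f,(I-K)f\rangle\ge\gamma\|f\|^2$ for all $f$.
\item[(b)] $\langle f,(I-K)f\rangle\ge\gamma\Var(f)$ for all $f$, and moreover $\int\kappa\le\eps$ and $\nu\le2\iota$.
\end{enumerate}
Then the chain started with density $\nu/\!\int\nu$ is killed within $2N$ steps with probability at least $\beta\eps N/8$.
\end{lemma}
\begin{proof}
Let $L=(I+K)/2$ be the lazy version of the chain, and let $q$ be the probability that the lazy chain is killed within $2N$ steps. Waiting only delays the killing, so it suffices to prove $q\ge\beta\eps N/8$. All $o(1)$ terms refer to $\eps\to0$.

The conditions $K1\le1$ and $K^*1\le1$ imply $\|K\|\le1$. Therefore
\begin{equation}\label{eq:lazy}
\|Lf\|^2\le\|f\|^2-\tfrac12\langle f,(I-K)f\rangle,
\end{equation}
and the same holds for $L^*$. In case (a) we get $\|L\|^2\le1-\gamma/2$, so
\[
1-q=\frac{\langle\nu,L^{2N}1\rangle}{\int\nu}\le\frac{(1-\gamma/2)^{N}}{\sqrt{\beta\eps}}=o(1).
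\]

Now assume (b), and suppose that $q<\beta\eps N/8$. In particular $q=o(1)$. If $f\ge0$ and $\int f=a$, then $0\le\int L^kf\le a$ for every $k$, and so $\Var(L^kf)\ge\|L^kf\|^2-a^2$. By~\eqref{eq:lazy} and induction,
\begin{equation}\label{eq:decay}
\|L^kf\|^2\le a^2+(1-\gamma/2)^k\|f\|^2.
\end{equation}
Again the same holds for $L^*$.

Let $f=(L^*)^N\nu/\!\int\nu$ be the density of the lazy chain after $N$ steps. We have $\int f\ge1-q$, and~\eqref{eq:decay} gives $\|f\|^2\le1+o(1)$. Hence $\|f-1\|=o(1)$.

The probability of being killed within $N$ lazy steps, as a function of the starting point, is
\[
\varphi=1-L^N1=\sum_{k<N}L^k(\kappa/2).
\]
For $k<N$ we have
\[
\int L^k(\kappa/2)=\langle1,(I-L)L^k1\rangle=\langle\iota/2,L^k1\rangle\ge\tfrac14\langle\nu,L^k1\rangle\ge\tfrac14\beta\eps(1-q).
\]
Thus $\int\varphi\ge(1-o(1))\beta\eps N/4$. On the other hand, $\|\kappa\|^2\le\int\kappa\le\eps$, so~\eqref{eq:decay} yields
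\[
\|\varphi\|\le\sum_{k<N}\big(\eps+(1-\gamma/4)^k\sqrt\eps\big)\le\eps N+4\eps^{0.2}\le2\eps N.
\]
The probability of surviving $N$ steps and being killed in the next $N$ steps is $\langle f,\varphi\rangle$. Therefore
\[
q\ge\langle f,\varphi\rangle\ge\int\varphi-\|f-1\|\,\|\varphi\|\ge(\beta/4-o(1))\eps N,
\]
a contradiction.
\end{proof}

\section{Algorithm}\label{sec:algorithm}

We now describe one round of the construction. The input is a frame $\sigma$ for which $\eps=b(\sigma)>0$ is sufficiently small. Put
\[
p=\eps^{0.2}\qquad\text{and}\qquad N=\lceil\eps^{-0.9}\rceil.
\]
Let $B_0$ be the set of bad edges of $\sigma$. Choose labels $s,u$ with $u\neq\bar s$ for which the set
\[
A_0=\{h:\sigma(h)=s,\ \sigma(h')=u\}
\]
has measure at least $\eps/d^2$, and put $\rho=\rho_{s,u}$.

We divide $S$ into two \emph{parts} $O_1$ and $O_2=S\setminus O_1$ as follows.
\begin{itemize}
\item In the colouring case, $O_1=\{s\}$.
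\item In the Schreier case with $u\ne s$, $O_1=\{s,\bar s\}$.
\item In the Schreier case with $u=s$, the part $O_1$ contains $s$ and has exactly one label from every set $\{t,\bar t\}$.
\end{itemize}
In each case $s\in O_1$ and $\bar u\in O_2$, and the map $t\mapsto\bar t$ either preserves both parts or exchanges them. Let $\Pi$ be the set of switches which preserve both parts, listed in a fixed order. Any two distinct labels $t,t'$ in the same part are exchanged by a member of $\Pi$, namely the switch which exchanges $t$ with $t'$ and $\bar t$ with $\bar t'$.

\begin{algorithm}[!htb]
\caption{improveFrame(Frame $\sigma$)}\label{alg:round}
\begin{algorithmic}[1]
\State Set $\sigma^*:=\sigma$ and $B:=B_0$
\ForAll{$\pi\in\Pi$}
  \State Add every edge to $B$ independently with probability $\eps^2$\label{line:cut}
  \State Flip every $\pi$-line of $(\sigma^*,B)$ independently with probability $p$\label{line:steer}
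\EndFor
\State Let $A$ be the set of all $h\in A_0$ such that $\sigma^*(h)=s$, $\sigma^*(h')=u$ and the $\rho$-line of $(\sigma^*,B)$ through $h$ has at most $2N$ pairs
\State Flip every $\rho$-line which meets $A$ independently with probability $1/2$
\State \Return the resulting frame $\tilde\sigma$
\end{algorithmic}
\end{algorithm}

After Line~\ref{line:cut} of Algorithm~\ref{alg:round} all $\pi$-lines are almost surely finite, so Line~\ref{line:steer} is well defined. The set $B$ always contains the bad edges of $\sigma^*$. Below, $\sigma^*$ and $B$ denote the values at the end of the loop, and the word ``good'' refers to the input frame $\sigma$.

In the iteration for $\pi$, the label of a given half-edge is replaced by its image under $\pi$ with probability $p$, whatever happened before. So a half-edge with initial label $t$ has label $t'$ in $\sigma^*$ with probability $P(t,t')$, where
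\[
P=\prod_{\pi\in\Pi}\big((1-p)I+p\pi\big).
\]
This matrix is doubly stochastic, satisfies $P(\bar t,\bar t')=P(t,t')$, and vanishes between different parts. Since $p$ is small, $P(t,t)\ge1/2$ for every $t$, and $P(t,t')\ge p/2$ whenever $t$ and $t'$ are in the same part.

A $\rho$-line alternately enters and leaves vertices with the labels
\[
(i_1,o_1)=(s,\bar u)\qquad\text{and}\qquad(i_2,o_2)=(u,\bar s).
\]
Note that $\bar o_j=i_{3-j}$, and that $i_j$ and $o_j$ lie in different parts. For a half-edge $g$ put
\[
w_j^+(g)=P(\sigma(g),o_j)\qquad\text{and}\qquad w_j^-(g)=P(\sigma(g),i_j).
\]
Each of $w_j^+$ and $w_j^-$ sums to $1$ over the half-edges at a vertex. Furthermore,
\begin{equation}\label{eq:weights}
w_j^+(g)+w_j^-(g)\ge p/2\ \text{ for all }g,\qquad w_j^+(g)=w_{3-j}^-(g')\ \text{ on good edges}.
\end{equation}

Define a Markov chain on the double cover as follows. In state $(y,j)$, choose a half-edge $g$ at $y$ with probability $w_j^+(g)$. If $g$ lies on a good edge $yz$, move to $(z,3-j)$. Otherwise the chain is killed. Let $K$ be the transition operator. By~\eqref{eq:weights} and mass transport, $K^*$ is given by the same rule with $w_j^-$ in place of $w_j^+$. Therefore $K^*1\le1$, and
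\begin{equation}\label{eq:kill}
\kappa(y,j)=\sum_g w_j^+(g),\qquad\iota(y,j)=\sum_g w_j^-(g),
\end{equation}
where both sums run over the half-edges at $y$ which are dummy or lie on a bad edge.

\begin{lemma}\label{lem:walk}
Let $h\in A_0$ be a half-edge at $x$, and let $q(x)$ be the probability that the chain started at $(x,1)$ is killed within $2N$ steps. Then $h\in A$ with probability at least $q(x)/4$.
\end{lemma}
\begin{proof}
We use $\sigma^*$ to define a walk from $(x,1)$. In state $(y,j)$, take the half-edge $g$ at $y$ with $\sigma^*(g)=o_j$. If $g$ lies on a good edge $yz$, move to $(z,3-j)$, and otherwise stop. We claim that this walk has the law of the chain.

Split every vertex into two vertices joined by a new edge. One of them keeps the half-edges whose label in $\sigma$ lies in $O_1$, and the other keeps the remaining half-edges. The result is a forest $H$. Call the components obtained from $H$ by deleting $B_0$ and all new edges \emph{cells}. Labels never leave their part during the loop, so every line used in Line~\ref{line:steer} lies in one cell. The restriction of $\sigma^*$ to a cell thus depends only on the random variables attached to the edges and half-edges of that cell. In particular, the restrictions to different cells are independent.

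The walk arrives in state $(y,j)$ through a half-edge whose label lies in the part of $i_j$. For the initial state, we regard $h$ as this half-edge. The walk leaves through a half-edge whose label lies in the part of $o_j$, which is the other part. So it traces a path in $H$ which starts with the edge of $h$ and crosses a new edge before every choice.

As $H$ is a forest, the cells in which the successive choices are made are all distinct. They also differ from the two distinct cells containing $h$ and $h'$. Hence, given the earlier choices, the next half-edge is $g$ with probability $w_j^+(g)$, which proves the claim. It also follows that the event
\[
\sigma^*(h)=s\quad\text{and}\quad\sigma^*(h')=u
\]
is independent of the walk and has probability $P(s,s)P(u,u)\ge1/4$.

On this event the $\rho$-line of $(\sigma^*,B)$ through $h$ starts at $h$. It follows the walk until it reaches a dummy half-edge or an edge of $B$. Since $B_0\subseteq B$, the line ends no later than the walk. So $h\in A$ if, in addition, the walk stops within $2N$ steps.
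\end{proof}

By Lemma~\ref{lem:cover} we can choose a graphing $Y$ with a spectral gap which is either the whole double cover or one of the two copies of $G$. In the latter case we take a copy which contains $(x,1)$ for at least half, in measure, of the vertices $x$ carrying a member of $A_0$. We normalise the measure on $Y$ and restrict $K$ to $Y$. Let $\cE_Y$ be the energy form of $Y$, and let $D\subseteq Y$ be the set of states $(y,j)$ such that $y$ has a dummy half-edge.

\begin{lemma}\label{lem:energy}
For every $f\in L^2(Y)$ we have
\[
\langle f,(I-K)f\rangle\ge\frac p{16}\Big(\cE_Y(f)+\int_Df^2\Big).
\]
\end{lemma}
\begin{proof}
Expanding the square and using mass transport gives
\[
2\langle f,(I-K)f\rangle=\int\sum_{g}w_j^+(g)\big(f(y,j)-f(z,3-j)\big)^2+\int(\kappa+\iota)f^2.
\]
Here the integrals are over $(y,j)\in Y$, and the sum is over the half-edges $g$ at $y$ which lie on a good edge $yz$.

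Each edge of $Y$ above a good edge occurs in the first term with total weight $w_j^+(g)+w_{3-j}^+(g')$, which is at least $p/2$ by~\eqref{eq:weights}. It occurs in $\cE_Y(f)$ with weight $2$. So the first term is at least $p/4$ times the contribution of the good edges to $\cE_Y(f)$.

Let $n(y)$ be the number of bad edges at $y$. Since $(a-a')^2\le2a^2+2a'^2$, the bad edges contribute at most $4\int nf^2$ to $\cE_Y(f)$. By~\eqref{eq:weights} and~\eqref{eq:kill}, we have $\kappa+\iota\ge(p/2)(n+1_D)$. Adding the two estimates proves the lemma.
\end{proof}

\begin{theorem}\label{thm:round}
There are constants $c,\eps_0>0$ such that for every frame $\sigma$ with $0<\eps=b(\sigma)\le\eps_0$ there is a frame $\tau$ with
\[
b(\tau)+c\,\eps^{0.9}\dist(\sigma,\tau)\le\eps-c\,\eps^{1.1}.
\]
\end{theorem}
\begin{proof}
Let $\nu$ be the indicator function of the set of states $(x,1)\in Y$ such that $x$ carries a member of $A_0$. Put $\beta=1/(2d^2)$. By the choice of $Y$ we have $\int\nu\ge\beta\eps$, and the corresponding members of $A_0$ also have measure at least $\beta\eps$. We check that Lemma~\ref{lem:hit} applies.

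Suppose first that almost every vertex has degree $d$. Then~\eqref{eq:kill} gives $\int\kappa\le\eps$. It also gives $\iota\ge P(s,s)\ge1/2$ on the support of $\nu$. By Lemma~\ref{lem:energy} and the spectral gap of $Y$, the form $\langle f,(I-K)f\rangle$ is at least a positive constant times $p\Var(f)$. As $p=\eps^{0.2}$, condition (b) holds for small $\eps$.

Otherwise $D$ has a positive measure $m$ which does not depend on $\sigma$. We have
\[
\|f\|^2=\Var(f)+\Big(\int f\Big)^2\qquad\text{and}\qquad m\Big(\int f\Big)^2\le2\int_Df^2+2\Var(f).
\]
So Lemma~\ref{lem:energy} and the spectral gap of $Y$ give condition (a) for small $\eps$.

In either case, Lemmas~\ref{lem:hit} and~\ref{lem:walk} show that
\[
a:=\E|A|\ge\frac14\cdot\beta\eps\cdot\frac{\beta\eps N}{8}\ge\frac{\beta^2}{32}\,\eps^{1.1}.
\]
The loop of Algorithm~\ref{alg:round} gives $\E|B|\le\eps+d|\Pi|\eps^2$ and $\E\dist(\sigma,\sigma^*)\le d|\Pi|p$. Now Lemma~\ref{lem:repair} yields, for small $\eps$ and some constant $C$,
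\begin{align*}
\E\,b(\tilde\sigma)&\le\eps+d|\Pi|\eps^2-a/4\le\eps-a/5,\\
\E\dist(\sigma,\tilde\sigma)&\le d|\Pi|\eps^{0.2}+4Na\le C\eps^{-0.9}a.
\end{align*}
Take $c=\min\{1/(10C),\beta^2/640\}$. Then
\[
\E\big[b(\tilde\sigma)+c\,\eps^{0.9}\dist(\sigma,\tilde\sigma)\big]\le\eps-a/10\le\eps-2c\,\eps^{1.1},
\]
and the result follows from Lemma~\ref{lem:derandom}.
\end{proof}

\subsection{Results}

Repeating the round shows that every approximate solution is close to an exact one.

\begin{theorem}\label{thm:stable}
Let $G$ be as in Theorem~\ref{thm:graphing}. There is a constant $C$ such that for every frame $\sigma$ there is a frame $\tau$ with $b(\tau)=0$ and $\dist(\sigma,\tau)\le C\,b(\sigma)^{0.1}$.
\end{theorem}
\begin{proof}
Assume first that $b(\sigma)\le\eps_0$. Put $\sigma_0=\sigma$, and obtain $\sigma_{n+1}$ from $\sigma_n$ by Theorem~\ref{thm:round}. We stop if $\eps_n=b(\sigma_n)$ becomes $0$. Since $\eps_{n+1}\le\eps_n-c\,\eps_n^{1.1}$, we have $\eps_n\to0$. By the concavity of $t\mapsto t^{0.1}$,
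\[
\dist(\sigma_n,\sigma_{n+1})\le\frac{\eps_n-\eps_{n+1}}{c\,\eps_n^{0.9}}\le\frac{10}{c}\big(\eps_n^{0.1}-\eps_{n+1}^{0.1}\big).
\]
These distances sum to at most $(10/c)\,b(\sigma)^{0.1}$. By the Borel--Cantelli lemma, the labels at almost every vertex change only finitely often. The limit is a frame $\tau$ with $b(\tau)=0$ at the required distance from $\sigma$.

By Corollary~\ref{cor:approx} there is a frame with $b\le\eps_0$, so there is also a frame with $b=0$. Any two frames are at distance at most $d$. Hence the case $b(\sigma)>\eps_0$ follows by increasing $C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:graphing}]
The case $d\le1$ is trivial. Otherwise, Theorem~\ref{thm:stable} gives a frame without bad edges. In the colouring case, give each edge the common label of its two halves. In the Schreier case, choose one label $t$ from each set $\{t,\bar t\}$. Give every edge with labels $t,\bar t$ the colour $t$, and orient it away from the half-edge labelled $t$.
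\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fiid}]
The \emph{Bernoulli graphing} of $T_d$ has as its vertices the isomorphism classes of rooted copies of $T_d$ with distinct vertex labels from $[0,1]$. Its measure is induced by independent uniform labels. Two classes are adjacent if one is obtained from the other by moving the root to a neighbour. This graphing is acyclic and $d$-regular. On functions of mean zero its averaging operator has norm at most $2\sqrt{d-1}/d$; see~\cite{BSV15,LN11}. For $d\ge3$ this is less than $1$, so Theorem~\ref{thm:graphing} applies.

Given the labels on $T_d$, map each vertex $v$ to the class of the labelled tree rooted at $v$. Almost surely this is an isomorphism onto a component of the Bernoulli graphing. Pulling back the colouring or the Schreier decoration gives a measurable equivariant function of the labels.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:group}]
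Split every label into two independent uniform labels. By Theorem~\ref{thm:fiid}, the first labels determine an identification of $T_d$ with the Cayley graph of $\Gamma$, up to translation by an element of $\Gamma$. Apply the given $\Gamma$-equivariant function to the second labels. The outcome does not depend on the translation, so it is a factor of iid. Given the first labels, its law is the image of the prescribed law under an automorphism of $T_d$. By invariance, this is the prescribed law itself.
\end{proof}

\end{document}
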